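\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{mainresult}{Main Result}
\newtheorem*{question}{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\n}{\mathfrak n}
\newcommand{\vv}{\mathfrak v}
\newcommand{\z}{\mathfrak z}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\title{Isospectral nilmanifolds and the undecidability of spectral rigidity}
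\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
To each integer polynomial we attach a closed Riemannian manifold that admits a non-trivial isospectral deformation if and only if the polynomial has no rational zero. Deformations through arbitrary smooth metrics are allowed. By the recent Diophantine definition of $\Z$ in $\Q$, it follows that spectral rigidity is undecidable in every sufficiently large dimension. The main geometric step shows that a metric which is close and isospectral to an almost flat nilmanifold metric is itself left-invariant, up to a diffeomorphism.
\end{abstract}

\tableofcontents

\section{Introduction}

Inverse spectral geometry asks how much of a closed Riemannian manifold can be recovered from the eigenvalues of its Laplacian. The local form of this problem is the subject of this paper. We call $(M,g_0)$ \textbf{spectrally rigid} if every $C^\infty$-continuous path of isospectral metrics starting at $g_0$ consists of metrics isometric to $g_0$. We call it \textbf{spectrally isolated} if every isospectral metric in some $C^\infty$-neighborhood of $g_0$ is isometric to $g_0$. Isolation implies rigidity, because isometry classes are closed in the space of metrics \cite{Ebin}.

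Negatively curved manifolds are rigid under smooth deformations \cite{GK,CS}. Flat, round and hyperbolic metrics are isolated \cite{Kuw,Tan,Sha}, and bi-invariant metrics are isolated among left-invariant ones \cite{GSS}. In the other direction there is a growing list of methods for producing isospectral manifolds. Sunada's covering method \cite{Sunada} was extended to connected groups by Sutton \cite{Sut}. This gave simply-connected homogeneous pairs, and later non-homeomorphic ones \cite{AYY}. Schueth found continuous families on simply-connected manifolds \cite{Sch}. The first continuous families came from the following theorem.

\begin{theorem}[Gordon--Wilson \cite{GW}, Gordon \cite{Gor}]
Let $\Gamma$ be a lattice in a simply-connected nilpotent Lie group $N$, and let $g$ be a left-invariant metric. If an automorphism $\Phi$ of $N$ sends each element of $\Gamma$ to an $N$-conjugate of itself, then $(\Gamma\backslash N,g)$ and $(\Gamma\backslash N,\Phi^*g)$ are isospectral.
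\end{theorem}

One might hope that the rigidity theorems and the constructions will eventually account for every case.

\begin{question}
Is there a criterion that tells, from an explicit description of a closed Riemannian manifold, whether it is spectrally rigid?
\end{question}

We show that no such criterion can be effective. A \textbf{rational nilmanifold} will mean a quotient $\Gamma\backslash N$ with a left-invariant metric, where the structure constants, the logarithms of generators of $\Gamma$ and the inner product are all given by rational numbers in some basis of the Lie algebra.

\begin{mainresult}[Theorems \ref{Thm:Examples} and \ref{Thm:Undecidable}]
For every polynomial $P$ with integer coefficients there is a rational two-step nilmanifold $M_P$ with the following properties.
\begin{enumerate}
\item If $P$ has a rational zero, then $M_P$ is spectrally isolated among all smooth metrics.
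\item If $P$ has no rational zero, then $M_P$ has a non-trivial isospectral deformation.
\end{enumerate}
Moreover, there is an $n_0$ such that, for each $n\geq n_0$, no algorithm decides whether an $n$-dimensional rational nilmanifold is spectrally rigid. The same holds for spectral isolation.
\end{mainresult}

Statements (1) and (2) use only classical results. The undecidability also uses the theorem that $\Z$ is Diophantine in $\Q$, which appears in recent preprints of Bhargava--Burungale \cite{BB} and Sun \cite{Sun}. These followed the negative solution of Hilbert's tenth problem over $\Q$ in \cite{OAI}.

The closest earlier work is that of Ouyang and Pesce \cite{OP,Pes}. They showed that on a two-step nilmanifold every isospectral deformation \emph{through left-invariant metrics} is of Gordon--Wilson type. To reach arbitrary metrics we prove that, near an almost flat nilmanifold of any step, every isospectral metric is left-invariant up to a diffeomorphism (Theorem \ref{Thm:Invariant}). The use of heat invariants for such a purpose goes back to \cite{Kuw,Tan,Sha}, where the background has constant curvature. A nilmanifold need not be a critical point of the heat invariants, and it may have genuine deformations. We deal with this by means of the Hilbert basis theorem.

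The paper is organized as follows. In Section \ref{Sec:Method} we find all isospectral metrics near an almost flat two-step nilmanifold. In Section \ref{Sec:Examples} we construct $M_P$ and prove the Main Result. Section \ref{Sec:Finite} shows that no computable number of eigenvalues suffices to test two nilmanifolds for isospectrality. Section \ref{Sec:Actions} treats the spectra of group actions.

\medskip\noindent
\textbf{Notation.}
\begin{enumerate}
\item $\Delta_g\geq0$ is the Laplacian on functions, $\Spec(g)$ is its spectrum with multiplicities, and $\lambda_1$ is its first positive eigenvalue.
\item $N$ is a simply-connected nilpotent Lie group with Lie algebra $\n$, $\Gamma\leq N$ is a lattice, and $M=\Gamma\backslash N$. Elements of $\n$ are regarded as vector fields on $M$. They preserve the normalized Haar measure $dx$.
\item $|c|$ is the Euclidean norm of the array $c$ of structure constants of $\n$ in an orthonormal basis.
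\end{enumerate}

\section{Isospectral Deformations of Nilmanifolds}\label{Sec:Method}

We first treat left-invariant metrics, and then show that in the almost flat case no other metrics need to be considered.

\subsection{Almost Inner Derivations}

In this subsection $N$ is two-step and $g_0$ is a left-invariant metric. Put $\z=[\n,\n]$ and let $\vv\cong\n/\z$ be its orthogonal complement. Then $M$ is a principal bundle with fiber the torus $\z/\Lambda$, where $\Lambda=\z\cap\log\Gamma$. Its base is the torus $\vv/L$, where $L$ is the projection of $\log\Gamma$. Hence
$$L^2(M)=\bigoplus_{\mu\in\Lambda^*}H_\mu ,$$
where $Z\in\z$ acts on $H_\mu$ as $2\pi i\mu(Z)$. Let $K_\mu\subset\vv$ be the kernel of the skew form $\omega_\mu=\mu([\cdot,\cdot])$.

A left-invariant metric $g$ amounts to a triple $(q,r,D)$. Here $r$ is the restriction of $g$ to $\z$, the $g$-orthogonal complement of $\z$ is the graph of $D\in\Hom(\vv,\z)$, and $q$ is the inner product that this graph induces on $\vv$. If $\{E_j\}$ is a $q$-orthonormal basis of $\vv$, then
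\begin{equation}\label{Eq:Laplacian}
\Delta_g|_{H_\mu}=-\sum_j\bigl(E_j+2\pi i\,\mu(DE_j)\bigr)^2+4\pi^2|\mu|_r^2 .
\end{equation}
We write $g_0=(q_0,r_0,0)$ and $g_D=(q_0,r_0,D)$.

\begin{definition}
The spaces of \textbf{inner} and of \textbf{$\Gamma$-almost inner} derivations are
$$\I=\{\ad_A|_{\vv}:A\in\vv\},\qquad
\A=\{D\in\Hom(\vv,\z):\ \mu\circ D|_{K_\mu}=0\text{ for all }\mu\in\Lambda^*\}.$$
\end{definition}

Clearly $\I\subset\A$. The next proposition is essentially due to Gordon--Wilson and Ouyang--Pesce. We include a proof because we need part (3) for neighborhoods rather than for paths.

\begin{proposition}\label{Prop:TwoStep}
\begin{enumerate}
\item If $D\in\A$, then $g_D$ is isospectral to $g_0$.
\item If $D-D'\in\I$, then $g_D$ and $g_{D'}$ are isometric. If $D\notin\I$, then $g_{tD}$ is isometric to $g_0$ for only countably many $t\in\R$.
\item Every left-invariant metric that is isospectral and sufficiently close to $g_0$ equals $g_D$ for some $D\in\A$.
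\end{enumerate}
\end{proposition}

\begin{proof}
Right translation by $\exp A$ is a diffeomorphism of $M$ that preserves each $H_\mu$ and changes $(q,r,D)$ into $(q,r,D\pm\ad_A)$. This proves the first half of (2). As $A$ varies, the forms $\mu\circ\ad_A$ fill the annihilator of $K_\mu$. So, up to conjugation by a right translation, the operator \eqref{Eq:Laplacian} depends on $D$ only through $\mu\circ D|_{K_\mu}$. This proves (1).

An isometry $(M,g_{tD})\to(M,g_0)$ lifts to a map $x\mapsto a\sigma(x)$ of $N$, with $\sigma$ an automorphism \cite{Wil}. The automorphism $\tau=a\sigma(\cdot)a^{-1}$ preserves $\Gamma$ and is determined by its restriction to $\Gamma$, so it belongs to a countable set. Write its differential on $\vv\oplus\z$ as $(x,z)\mapsto(\alpha x,\beta x+\gamma z)$. Since $\sigma_*$ maps the graph of $tD$ onto $\vv$, we have $\beta+t\gamma D=\ad_A\circ\,\alpha$ for some $A\in\vv$. If the same $\tau$ occurs for $t'$ and $A'$, subtraction gives $(t-t')D=\ad_{\alpha^{-1}(A-A')}$. When $D\notin\I$ this forces $t=t'$, which completes (2).

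For (3), fix $\mu$. On $H_\mu$ the flows of the vector fields in $K_\mu$ commute with all right translations. In particular they commute with each other and preserve the finite-dimensional eigenspaces of $\Delta_{g_0}$. Thus
$$H_\mu=\bigoplus_{\xi\in\Xi_\mu}H_{\mu,\xi},\qquad \Xi_\mu\subset K_\mu^*,$$
where $x\in K_\mu$ acts on $H_{\mu,\xi}\neq0$ as $2\pi i\xi(x)$. Each summand is invariant under right translations, and hence under every left-invariant Laplacian. Multiplication by characters of $\vv/L$ shows that $\Xi_\mu$ is invariant under translation by $L^*|_{K_\mu}$. So $\Xi_\mu$ spans $K_\mu^*$ affinely.

Let $g_i=(q_i,r_i,D_i)$ be isospectral to $g_0$ and converge to it. The lowest eigenvalue $e_{\mu,\xi}(g)$ on $H_{\mu,\xi}$ is continuous in $g$, and $e_{\mu,\xi}(g_i)$ lies in the discrete set $\Spec(g_0)$. Therefore, for each fixed $(\mu,\xi)$,
\begin{equation}\label{Eq:Eventually}
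e_{\mu,\xi}(g_i)=e_{\mu,\xi}(g_0)\quad\text{for all large }i.
\end{equation}
We have $e_{0,\xi}(g_i)=4\pi^2|\xi|^2_{q_i}$ for $\xi\in L^*$, and finitely many $\xi$ determine $q_i$. So $q_i=q_0$ for large $i$.

Now take the basis in \eqref{Eq:Laplacian} adapted to $K_\mu\oplus K_\mu^\perp$. For $g=(q_0,r,D)$, the operator $\Delta_g$ on $H_{\mu,\xi}$ is conjugate by a right translation to
\begin{equation}\label{Eq:Sector}
-\sum_{E_j\in K_\mu^\perp}E_j^2+4\pi^2\Bigl(\bigl|\xi+\mu\circ D|_{K_\mu}\bigr|^2+|\mu|_r^2\Bigr).
\end{equation}
Hence $e_{\mu,\xi}(g_i)-e_{\mu,\xi}(g_0)$ is an affine function of $\xi$, with linear part $8\pi^2\langle\xi,\mu\circ D_i|_{K_\mu}\rangle$. Apply \eqref{Eq:Eventually} to an affine basis in $\Xi_\mu$. We get $\mu\circ D_i|_{K_\mu}=0$ and $|\mu|_{r_i}=|\mu|_{r_0}$ for large $i$. Finitely many $\mu$ suffice to determine $r_i$ and to cut out the linear space $\A$. So $r_i=r_0$ and $D_i\in\A$ for large $i$, which proves (3).
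\end{proof}

\subsection{Reduction to Left-Invariant Metrics}

Now $N$ may have any step. The heat invariants of a closed $n$-manifold are defined by
$$\tr e^{-t\Delta_g}\sim(4\pi t)^{-n/2}\sum_{j\ge0} a_j(g)t^j .$$
Each $a_j$ is the integral of a universal polynomial in the curvature and its covariant derivatives, of total order $2j$ in the derivatives of $g$. We need the leading terms.

\begin{theorem}[Branson--Gilkey--\O rsted \cite{BGO}]\label{Thm:BGO}
For $k\geq3$ there is a constant $\gamma_k>0$ such that
$$(-1)^ka_k(g)=\gamma_k\int_M\Bigl((k^2-k-1)|\nabla^{k-2}\mathrm{scal}|^2+2|\nabla^{k-2}\Ric|^2+\cdots\Bigr)\,d\mathrm{vol}_g ,$$
where the omitted terms are at least cubic in the curvature and its covariant derivatives.
\end{theorem}

\begin{theorem}\label{Thm:Invariant}
For each $n$ there is a rational number $\varepsilon_n>0$ with the following property. Let $g_0$ be a left-invariant metric on an $n$-dimensional nilmanifold $M$ such that
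\begin{equation}\label{Eq:AlmostFlat}
|c|^2\leq\varepsilon_n\lambda_1(g_0).
\end{equation}
Then every smooth metric $g$ that is isospectral and sufficiently $C^\infty$-close to $g_0$ is isometric to a left-invariant metric $\bar g$. Moreover $\bar g\to g_0$ as $g\to g_0$.
\end{theorem}

\begin{proof}
Suppose $|c|^2\leq\varepsilon\lambda_1$, where $\varepsilon$ will be chosen at the end. This condition is scale invariant, so we may assume $\lambda_1=1/\varepsilon$ and $|c|\leq1$.

Let $X_1,\dots,X_n$ be a $g_0$-orthonormal basis of $\n$, and identify a metric with the matrix function $G=(g(X_i,X_j))$. Thus $g_0$ corresponds to $\mathrm{Id}$, and the left-invariant metrics are the constant matrices. For a word $I=(i_1,\dots,i_l)$ put $X_I=X_{i_1}\cdots X_{i_l}$, and let
$$\|h\|_j^2=\sum_{|I|\leq j}\int_M|X_Ih|^2\,dx .$$

\smallskip\noindent\emph{Step 1: the choice of a heat invariant.}
By the Koszul formula,
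$$A_j(G):=\frac{a_j(g)}{\mathrm{vol}(g_0)}=\int_Mp_j(G,X_IG,c)\,dx ,$$
where $p_j$ depends only on $n$ and $j$. It is a polynomial in $c$ and in the derivatives $X_IG$ with $|I|\geq1$. It is homogeneous of weight $2j$, where $c$ has weight $1$ and $X_IG$ has weight $|I|$. Its coefficients are polynomials in the entries of $G$ and in $(\det G)^{\pm1/2}$.

Treat $G$ and $c$ as indeterminates and set
$$f_j(G,c)=p_j(G,0,c)-p_j(\mathrm{Id},0,c).$$
These elements lie in the Noetherian ring $\R[G,(\det G)^{\pm1/2},c]$. So there is a $k\geq3$, depending only on $n$, such that
\begin{equation}\label{Eq:Noether}
f_k=b_0f_0+\cdots+b_{k-1}f_{k-1}
\end{equation}
with $b_j$ in this ring. The $b_j$ are bounded on the set where $|G-\mathrm{Id}|\leq\frac12$ and $|c|\leq1$. From now on $C$ denotes constants that depend only on $n$.

\smallskip\noindent\emph{Step 2: gauge.}
Let $\delta$ be the divergence of $g_0$. For a small vector field $V$ let $\varphi_V(x)=\exp_xV(x)$, using the Riemannian exponential map of $g_0$. The $1$-form $\delta(\varphi_V^*g)$ is $L^2$-orthogonal to the Killing fields of $g_0$. Its derivative in $V$ at $(0,g_0)$ is $V\mapsto\delta\mathcal L_Vg_0$. This is a self-adjoint elliptic operator whose kernel consists of the Killing fields.

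Apply the implicit function theorem with $g\in C^{2k+3}$ and with $V\in C^{2k+1,1/2}$ orthogonal to the Killing fields. We may then replace $g$ by an isometric metric $G$ that satisfies $\delta G=0$ and tends to $\mathrm{Id}$ in $C^{2k}$ as $g\to g_0$. This does not change $A_0,\dots,A_k$.

Write $G=\bar G+h$, where $\bar G=\int_MG\,dx$. We will prove that $h=0$. The operator $\delta$ has constant coefficients in our frame, so it commutes with averaging and $\delta h=0$. That is,
\begin{equation}\label{Eq:Gauge}
\textstyle\sum_iX_ih_{ij}\ \text{ is a universal bilinear expression in $c$ and $h$.}
\end{equation}
Every $X_Ih$, including $h$ itself, has mean zero. The Poincar\'e inequality therefore gives
\begin{equation}\label{Eq:Poincare}
\|h\|_{k-1}^2\leq\varepsilon\|h\|_k^2 .
\end{equation}
Put $\eta=|\bar G-\mathrm{Id}|+\max_{|I|\leq k}\sup|X_Ih|$. This tends to $0$ as $g\to g_0$.

\smallskip\noindent\emph{Step 3: expansion at $\bar G$.}
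For $j\leq k$, expand $A_j(\bar G+h)$ in powers of $h$. The linear term is a combination, with constant coefficients, of the integrals of the $X_Ih$. It therefore vanishes, and
\begin{equation}\label{Eq:Taylor}
A_j(G)-A_j(\mathrm{Id})=f_j(\bar G,c)+Q_j(\bar G;h)+R_j .
\end{equation}
Here $Q_j$ is quadratic in $h$. Each term of $R_j$ is the integral of a smooth function of $(\bar G,h,c)$ times at least three factors $X_Ih$.

In every term the orders of the factors add up to at most $2j$. After integrating by parts we may assume that each factor has order at most $j$. Estimating two factors in $L^2$ and the others uniformly, we find
\begin{equation}\label{Eq:Upper}
\begin{gathered}
|Q_j(\bar G;h)|\leq C\|h\|_j^2,\\
|R_j|+|Q_j(\bar G;h)-Q_j(\mathrm{Id};h)|\leq C\eta\|h\|_j^2 .
\end{gathered}
\end{equation}

\smallskip\noindent\emph{Step 4: a lower bound for $Q_k$.}
Call a quantity \emph{negligible} if it is bounded by $C\|h\|_k\|h\|_{k-1}$. A quadratic term of weight $2k$ that contains a factor $c$ involves at most $2k-1$ derivatives, so it is negligible. Modulo negligible terms we may therefore commute the $X_i$ and, by \eqref{Eq:Gauge}, discard divergences of $h$.

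The curvature of $g_0$ and its covariant derivatives all contain factors $c$. So the terms omitted in Theorem \ref{Thm:BGO} contribute negligibly to $Q_k(\mathrm{Id};h)$. For the same reason the two displayed terms contribute, modulo negligible terms, only the squares of the top-order parts of their linearizations. The square coming from the scalar curvature is non-negative. Once divergences are discarded, the top-order part of the linearized Ricci tensor is
$$-\tfrac12\Bigl(\sum_lX_l^2h_{ij}+X_iX_j\tr h\Bigr).$$
Apply $X_I$ with $|I|=k-2$, take the squared $L^2$-norm, and sum over $I$. The cross term is negligible, because an integration by parts produces a divergence of $h$. The square of the second summand is non-negative. The square of the first is $\frac14\sum_{|J|=k}\int|X_Jh|^2\,dx$, up to negligible terms. Hence
\begin{equation}\label{Eq:Lower}
(-1)^kQ_k(\mathrm{Id};h)\geq\tfrac12\gamma_k\|h\|_k^2-C\|h\|_k\|h\|_{k-1}.
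\end{equation}

\smallskip\noindent\emph{Step 5: conclusion.}
By isospectrality the left side of \eqref{Eq:Taylor} is zero. For $j<k$, \eqref{Eq:Upper} then gives $|f_j(\bar G,c)|\leq C\|h\|_{k-1}^2$. By \eqref{Eq:Noether} the same bound holds for $f_k(\bar G,c)$. Now take $j=k$ in \eqref{Eq:Taylor} and use \eqref{Eq:Upper}, \eqref{Eq:Lower} and \eqref{Eq:Poincare}. We obtain
$$\bigl(\tfrac12\gamma_k-C\eta\bigr)\|h\|_k^2\leq C\|h\|_k\|h\|_{k-1}\leq C\sqrt\varepsilon\,\|h\|_k^2 .$$
Choose a rational $\varepsilon=\varepsilon_n$ with $C\sqrt{\varepsilon_n}<\gamma_k/4$. When $g$ is so close to $g_0$ that $C\eta<\gamma_k/4$, we get $h=0$. Thus $g$ is isometric to the left-invariant metric $\bar G$.
\end{proof}

Combining Theorem \ref{Thm:Invariant} with Proposition \ref{Prop:TwoStep} gives the criterion we will use.

\begin{corollary}\label{Cor:Criterion}
Let $(M,g_0)$ be a two-step nilmanifold satisfying \eqref{Eq:AlmostFlat}. Every smooth metric that is isospectral and sufficiently close to $g_0$ is isometric to $g_D$ for some $D\in\A$. In particular, $(M,g_0)$ is spectrally isolated if $\A=\I$, and it is not spectrally rigid if $\A\neq\I$.
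\end{corollary}

\section{Building the Examples}\label{Sec:Examples}

The definition of $\A$ involves only \emph{rational} functionals $\mu$. This is where arithmetic enters. (On the dependence of almost inner derivations on the ground field, see \cite{BDV}.) We pass from polynomials to spaces of matrices, and from these to Lie algebras. The encoding of equations by rank conditions, with which the next proof begins, is standard; see \cite{BFS}.

\begin{lemma}\label{Lem:Matrices}
From $P\in\Z[x_1,\dots,x_m]$ one can compute finite-dimensional $\Q$-vector spaces $X,Y$ and subspaces $S_0\subset S\subset X\otimes Y$ such that:
\begin{enumerate}
\item $S_0$ has codimension one in $S$ and is spanned by tensors of rank one;
\item $S\setminus S_0$ contains a tensor of rank one if and only if $P$ has a rational zero.
\end{enumerate}
The dimensions of $X$ and $Y$ are bounded in terms of $m$ and $\deg P$.
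\end{lemma}

\begin{proof}
Introduce an unknown $y_\alpha$ for each monomial $x^\alpha$ of degree at most $\deg P$, and let $p$ be their number. The equation $P=0$ is equivalent to a system consisting of $y_0=1$, the relations $y_\alpha y_\beta=y_0y_{\alpha+\beta}$, and one linear relation among the products $y_0y_\alpha$. Replace each product $y_\alpha y_\beta$ by the entry $F_{\alpha\beta}$ of a symmetric matrix with $F_{00}=1$. This defines an affine space $\mathcal F$ of non-zero rational $p\times p$ matrices. It contains a matrix of rank one exactly when $P$ has a rational zero. If $\mathcal F$ is empty, replace it by the set consisting of the $2\times2$ identity matrix, and take $p=2$.

Write $\mathcal F=F+\mathrm{span}(B_1,\dots,B_s)$, and split each $B_j$ into rows as $B_j=\sum_{l=1}^pe_l\otimes b_{jl}$. Put
$$X=\Q^p\oplus\mathrm{span}(e'_1,\dots,e'_p),\qquad Y=\Q^p\oplus\mathrm{span}(h_0,\dots,h_s),$$
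and view $X\otimes Y$ as a space of $2\times2$ block matrices. Let $S_0$ be spanned by the matrix units in the two off-diagonal blocks, together with the tensors
$$(e_l+e'_l)\otimes(b_{jl}+h_j),\qquad 1\leq j\leq s,\quad 1\leq l\leq p .$$
Let $S=S_0+\Q T$, where $T$ is block diagonal with blocks $F$ and $\sum_le'_l\otimes h_0$. An element of $S$ has arbitrary off-diagonal blocks, and its diagonal blocks have the form
$$tF+\sum_{j,l}t_{jl}\,e_l\otimes b_{jl}\qquad\text{and}\qquad\sum_le'_l\otimes\Bigl(th_0+\sum_jt_{jl}h_j\Bigr).$$
It lies in $S_0$ exactly when $t=0$. This proves (1).

Suppose that such an element has rank one and $t\neq0$, and scale it so that $t=1$. The rows of the second block are proportional and all begin with $1$, so they are equal. Thus $t_{jl}=t_j$ does not depend on $l$. The first block is then $F+\sum t_jB_j\in\mathcal F$, and it has rank one.

Conversely, if $F+\sum t_jB_j=u\otimes v$, then
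$$\Bigl(u+\sum_le'_l\Bigr)\otimes\Bigl(v+h_0+\sum_jt_jh_j\Bigr)\in S\setminus S_0 .\qedhere$$
\end{proof}

Enlarge each of $X$ and $Y$ by one dimension, keeping $S$ and $S_0$ unchanged. Write the enlarged $Y$ as $Y_1\oplus\Q e$, so that $S\subset X\otimes Y_1$. Let
$$U=S^\perp\subset(X\otimes Y)^*=\Hom(X,Y^*).$$
Define a two-step nilpotent Lie algebra $\n_P=\vv\oplus\z$ by
$$\vv=(X\oplus U)\otimes\R,\qquad\z=Y^*\otimes\R,\qquad[u,x]=u(x)\quad(u\in U,\ x\in X),$$
with $X$ and $U$ abelian and $\z$ central. The extra dimension in $X$ ensures that $[\n_P,\n_P]=\z$.

Choose bases of $X$ and $Y$, the dual basis of $Y^*$, and a basis of $U$ consisting of integer matrices. Let $L\subset\vv$ and $\Lambda_0\subset\z$ be the lattices spanned by these bases. Then $\Gamma_P=\exp(L\oplus\frac12\Lambda_0)$ is a lattice in the corresponding simply-connected group $N_P$.

Finally, choose $D_P\in(X\otimes Y)^*=\Hom(X,Y^*)$ that vanishes on $S_0$ but not on $S$. Extend it by zero on $U$ to an element of $\Hom(\vv,\z)$.

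\begin{lemma}\label{Lem:Algebra}
We have $D_P\notin\I$. If $P$ has a rational zero, then $\A=\I$. Otherwise $\A=\I\oplus\R D_P$.
\end{lemma}

\begin{proof}
A map $D$ is inner exactly when $D|_X\in U\otimes\R$ and $D|_U$ is evaluation at some vector of $X\otimes\R$. In particular $D_P$ is not inner. For $\mu\in Y$, the space $K_\mu$ is the real span of
$$\{x\in X:x\otimes\mu\in S\}\ \oplus\ \{u\in U:\mu\circ u=0\}.$$
So $D\in\A$ if and only if both of the following hold:
\begin{enumerate}
\item[(a)] $D|_X$, viewed as a functional on $X\otimes Y$, kills all rank one tensors in $S$;
\item[(b)] $\mu(Du)=0$ whenever $\mu\in Y$ and $u\in U$ satisfy $\mu\circ u=0$.
\end{enumerate}

We claim that (b) forces $D|_U$ to be an evaluation. Let $w\in Y^*$ vanish on $Y_1$ and satisfy $w(e)=1$. Then
$$U=U_1\oplus(X^*\otimes w),\qquad U_1=\{u\in U:e\circ u=0\}.$$
By (b), $D(\phi\otimes w)$ is a multiple of $w$ for every $\phi\in X^*$. Hence it equals $\phi(x_0)w$ for a fixed $x_0\in X\otimes\R$. Subtracting evaluation at $x_0$, we may assume that $D$ vanishes on $X^*\otimes w$.

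Let $u\in U_1$. By (b), $e(Du)=0$. For $\mu\in Y_1$ put $u'=u-(\mu\circ u)\otimes w$. Then $(\mu+e)\circ u'=0$, so (b) gives
$$0=(\mu+e)(Du')=\mu(Du).$$
Thus $Du=0$, which proves the claim.

It follows that $\A/\I$ is the space of real functionals on $S$ that kill its rank one tensors. By Lemma \ref{Lem:Matrices}, these tensors span $S$ if $P$ has a rational zero, and they span $S_0$ otherwise.
\end{proof}

We may add an abelian summand $\R^j$, with lattice $\Z^j$, to $\vv$. It lies in every $K_\mu$, so every element of $\A$ vanishes on it. Extending $D_P$ by zero, we see that Lemma \ref{Lem:Algebra} remains true. In this way the dimension $n$ can be raised at will.

It remains to choose the metric. Let $g_0$ make the chosen basis orthogonal, with the vectors in $\vv$ of length $1$ and those in $\z$ of rational length $\rho\leq1$. The base torus is the standard one, and $|\mu|\geq2$ for every non-zero $\mu\in\Lambda^*$. So \eqref{Eq:Laplacian} gives $\lambda_1=4\pi^2$. On the other hand $|c|$ is proportional to $\rho$. We take $\rho$ small enough that $|c|^2\leq\varepsilon_n$, and set
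$$M_P=(\Gamma_P\backslash N_P,\,g_0).$$
Corollary \ref{Cor:Criterion}, Proposition \ref{Prop:TwoStep} and Lemma \ref{Lem:Algebra} now yield the following.

\begin{theorem}\label{Thm:Examples}
If $P$ has a rational zero, then $M_P$ is spectrally isolated among all smooth metrics. If $P$ has no rational zero, then $t\mapsto g_{tD_P}$ is a non-trivial isospectral deformation of $M_P$, and every isospectral metric sufficiently close to $g_0$ is isometric to a member of this family.
\end{theorem}

The arithmetic input is the following statement. It combines the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat} with the existence of a Diophantine definition of $\Z$ in $\Q$ \cite[Theorem A]{BB}, \cite[Theorem 1.1]{Sun}.

\begin{theorem}\label{Thm:H10}
For every recursively enumerable set $\HH\subset\N$ there is a polynomial $P\in\Z[a,x_1,\dots,x_m]$ such that, for all $a\in\N$, we have $a\in\HH$ if and only if $P(a,\cdot)$ has a zero in $\Q^m$.
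\end{theorem}

Fix a recursively enumerable set $\HH$ that is not recursive, such as the halting set.

\begin{theorem}\label{Thm:Undecidable}
There is an $n_0$ with the following property. For each $n\geq n_0$ there is a computable sequence $(M_a)_{a\in\N}$ of $n$-dimensional rational two-step nilmanifolds such that
$$M_a\text{ is spectrally isolated}\iff M_a\text{ is spectrally rigid}\iff a\in\HH .$$
Hence neither property is decidable in dimension $n$.
\end{theorem}

\begin{proof}
Take $P$ as in Theorem \ref{Thm:H10}. The polynomials $P(a,\cdot)$ have bounded degree and a fixed number of variables. So the Lie algebras $\n_{P(a,\cdot)}$ have dimension at most some $n_0$. Raise the dimension of each to $n$, and let $M_a=M_{P(a,\cdot)}$. The construction uses only linear algebra over $\Q$ and the single rational constant $\varepsilon_n$, so the sequence is computable. Now apply Theorem \ref{Thm:Examples}.
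\end{proof}

\begin{remark}
\begin{enumerate}
\item The set of $a$ for which $M_a$ has a non-trivial isospectral deformation is not recursively enumerable. So no effective list of constructions with checkable hypotheses can produce all such deformations. Likewise, for any sound, recursively axiomatized theory, some $M_a$ has a deformation whose existence that theory cannot prove.
\item For $p\geq3$ and $P=(x^p+y^p-1)^2+(xyz-1)^2$, the existence of a non-trivial isospectral deformation of $M_P$ is equivalent to Fermat's Last Theorem for the exponent $p$.
\item We have not estimated $n_0$, and the value our construction gives is very large. The method says nothing about simply-connected manifolds. It also does not show that $M_a$, for $a\in\HH$, is determined by its spectrum globally.
\end{enumerate}
\end{remark}

\section{Finite Parts of the Spectrum}\label{Sec:Finite}

Buser and Courtois \cite{BC} showed that two hyperbolic surfaces are isospectral once sufficiently many of their eigenvalues agree. The number needed depends only on the genus and on a lower bound for the injectivity radius. For nilmanifolds, no bound of this kind can be computed, even from a complete description of both manifolds.

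Write $D_a=D_{P(a,\cdot)}$, and let $M_a'$ be the manifold underlying $M_a$ with the metric $g_{\sqrt2D_a}$.

\begin{proposition}
The nilmanifolds $M_a$ and $M'_a$ are isospectral if and only if $a\notin\HH$. There is no computable function $f$ such that $M_a$ and $M_a'$ are isospectral whenever their first $f(a)$ eigenvalues agree.
\end{proposition}

\begin{proof}
By Lemma \ref{Lem:Algebra}, $a\notin\HH$ exactly when $D_a\in\A$. In that case the two manifolds are isospectral.

For the converse we read off the eigenvalues from \eqref{Eq:Sector}, as in \cite{Pes}. By the Stone--von Neumann theorem, the first term of \eqref{Eq:Sector} is a direct sum of copies of a harmonic oscillator. Its eigenvalues are $2\pi\sum_j(2k_j+1)d_j$, where the $k_j\geq0$ are integers and $\pm id_j$ are the non-zero eigenvalues of $\omega_\mu$. The $d_j$ are algebraic.

If $x\in K_\mu\cap L$, then $\exp x\in\Gamma$ and $\mu([x,\cdot])=0$. So right translation by $\exp x$ is trivial on $H_\mu$, and every $\xi\in\Xi_\mu$ is rational. Therefore
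$$\Spec(M_a)\subset\pi^2\Q+\pi\overline\Q .$$
Suppose $D_a\notin\A$. Then there are $\mu$ and $\xi\in\Xi_\mu$ for which $\langle\xi,\mu\circ D_a|_{K_\mu}\rangle$ is a non-zero rational number. By \eqref{Eq:Sector}, $M'_a$ has an eigenvalue $\pi^2\alpha+\pi\beta$ with $\alpha\in\Q(\sqrt2)\setminus\Q$ and $\beta$ algebraic. Since $\pi$ is transcendental, this is not an eigenvalue of $M_a$.

Now suppose that $f$ exists. Given $a$, test whether $\mu\circ D_a|_{K_\mu}=0$ for each of the finitely many $\mu\in\Lambda^*$ with $|\mu|\leq f(a)$. If some test fails, then $a\in\HH$.

If all tests succeed, the two Laplacians are unitarily equivalent on these $H_\mu$. On the remaining $H_\mu$ their eigenvalues exceed $4\pi^2f(a)^2$, and $H_0$ alone carries at least $f(a)$ eigenvalues below that level. So the first $f(a)$ eigenvalues agree. The manifolds are then isospectral, and $a\notin\HH$. We have decided membership in $\HH$, which is impossible.
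\end{proof}

\section{Group Actions}\label{Sec:Actions}

Two measure-preserving actions of a group are \textbf{isospectral} if the associated unitary representations on $L^2$ are equivalent. Von Neumann's theorem \cite{vN} classifies ergodic abelian actions with discrete spectrum by their eigenvalues. Sutton \cite{Sut} used his homogeneous spaces to show that its analogue fails for certain lattices. Our examples point to a different difficulty, which is already present for abelian groups. Once translations of a torus are replaced by unipotent affine maps, isospectrality itself cannot be tested.

Keep the notation of Section \ref{Sec:Examples} for the polynomial $P(a,\cdot)$. Let $\Z^d\subset X$ be spanned by the chosen basis, and let $\mathbb T_a$ be the quotient of $(U\oplus Y^*)\otimes\R$ by its integer lattice. For $t\in\R$ the formula
$$\alpha_t(x)(u,z)=\bigl(u,\ z+u(x)+tD_ax\bigr),\qquad x\in\Z^d,$$
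defines a (non-ergodic) action of $\Z^d$ on $\mathbb T_a$ by unipotent affine maps. Both $d$ and $\dim\mathbb T_a$ are at most $n_0$.

\begin{proposition}
The actions $\alpha_0$ and $\alpha_{\sqrt2}$ are isospectral if and only if $a\notin\HH$. Hence isospectrality is undecidable for unipotent affine actions of free abelian groups on tori, with coefficients in $\Q(\sqrt2)$.
\end{proposition}

\begin{proof}
The space $L^2(\mathbb T_a)$ is the sum, over integral $\mu\in Y$, of the spaces of functions $\psi(u)e^{2\pi i\mu(z)}$. On such a space, composition with $\alpha_t(x)$ multiplies $\psi$ by $e^{2\pi i\mu(u(x)+tD_ax)}$.

Suppose $a\notin\HH$. Then $\mu\circ D_a$ vanishes on $\{x:x\otimes\mu\in S\}$. The annihilator of this subspace of $X$ is $\{\mu\circ u:u\in U\}$. So $\mu\circ D_a=\mu\circ u_\mu$ on $X$ for some $u_\mu\in U$. Translating $\psi$ by $tu_\mu$ on each summand gives a unitary operator that intertwines $\alpha_0$ and $\alpha_t$.

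Suppose $a\in\HH$. Then there are integral $x$ and $\mu$ with $x\otimes\mu\in S\setminus S_0$. So $\mu(u(x))=0$ for all $u$, and $\alpha_{\sqrt2}(x)$ has the eigenvalue $e^{2\pi i\sqrt2\,\mu(D_ax)}\neq1$. On each summand, $\alpha_0(x)$ is multiplication by a character of the variable $u$. Such an operator is either the identity or has no eigenvectors. Thus $1$ is the only eigenvalue of $\alpha_0(x)$, and the two actions are not isospectral.
\end{proof}

\end{document}
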